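\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newcommand{\qed}{\hfill$\square$\par\medskip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\fl}{fl}

\begin{document}

\title{Exact and backward stable interpolation at arbitrary nodes\\ in $O(n\log^2 n)$ operations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that polynomial interpolation can be fast, exact and backward stable at the same time. For arbitrary complex nodes, we compute the barycentric weights and $n$ values of the interpolant in $O(n\log^2 n)$ operations, the cost of the classical unstable algorithms. The backward error is of the same order as that of the quadratic barycentric formula. There is no truncation error and no tolerance, and the operation count does not depend on the precision. We prove the analogous result for the product of a Cauchy matrix by a vector. With one more logarithmic factor, we evaluate a polynomial at $n$ arbitrary points with the error bound of Horner's rule.
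\end{abstract}

\section{Introduction}

In 1972, Fiduccia, Horowitz, and Moenck and Borodin discovered that the fast Fourier transform (FFT) speeds up the evaluation and interpolation of polynomials at arbitrary points \cite{FID,HOR,MB}. In their final form \cite{BM}, these algorithms take $O(n\log^2 n)$ operations. At this cost they yield $n$ values of the {\it first barycentric formula}
\begin{equation}\label{first}
p(t;f):=\ell(t)\sum_{j=1}^n\frac{\lambda_jf_j}{t-x_j},\qquad
\ell(t):=\prod_{j=1}^n(t-x_j),\qquad
\lambda_j:=\prod_{i\ne j}\frac1{x_j-x_i},
\end{equation}
which is the polynomial of degree less than $n$ with values $f_j$ at the nodes $x_j$. Gerasoulis \cite{GER} obtained the same bound for Trummer's problem, the multiplication of a Cauchy matrix by a vector.

These algorithms are basic tools in computer algebra, but they are numerically unstable. They can lose a number of digits proportional to $n$, and in double precision they fail at moderate degrees \cite[\S3.3]{PAN}. On the other hand, Higham \cite{HIGHAM} proved that evaluating \eqref{first} as it is written is backward stable. This takes $\Theta(n^2)$ operations.

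Special nodes with known weights do not remove the difficulty. Mascarenhas \cite{MASC} showed that the closed form weights of the Chebyshev points do not match the rounded nodes, and that the mismatch can cause errors of order $n^2\epsilon$ in \eqref{first}, where $\epsilon$ is the machine precision. Weights recomputed from the rounded nodes are much better. He regarded their quadratic cost as a drawback of \eqref{first}, and doubted that Fourier techniques could produce them accurately.

The literature deals with this conflict by giving up exactness. The fast multipole method \cite{GR} truncates series at an order dictated by a tolerance. It was applied to interpolation by Dutt, Gu and Rokhlin \cite{DGR} and by Pan \cite{PAN}, and Ou, Michelle and Xia \cite{OMX} proved that a version of it is backward stable. Other authors combine truncation with fast polynomial arithmetic \cite{PRT,MOROZ,IM}. In particular, Moroz \cite{MOROZ} and Imbach and Moroz \cite{IM} achieve nearly linear bit complexity for multipoint evaluation, working with a multiple of the number of bits requested. In all these methods the number of operations grows with the accuracy. To our knowledge, no exact algorithm of nearly linear cost was known to be stable for arbitrary nodes.

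In this article we present one, with the same $O(n\log^2 n)$ operation count as the classical algorithms. Section~\ref{secResults} states the results. Section~\ref{secCure} explains informally where the instability comes from and how we remove it, and Section~\ref{secEnd} lists some questions that remain. The proofs are in the appendices.

\section{The stability of fast interpolation and evaluation}\label{secResults}

Formula \eqref{first} is made of sums of reciprocals of differences and of products of differences. We therefore consider distinct complex numbers $z_1,\dots,z_n$, complex {\it charges} $q_1,\dots,q_n$, and the problem of computing all the numbers
\begin{equation}\label{SP}
S_i:=\sum_{j\ne i}\frac{q_j}{z_i-z_j}\qquad\text{and}\qquad P_i:=\prod_{j\ne i}(z_i-z_j).
\end{equation}
Our first theorem solves this problem, and the other two follow from it.

\subsection{Formal results}

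The data are complex floating point numbers. We describe the arithmetic by a single parameter $u$ such that
\begin{equation}\label{model}
\fl(a\ \mathrm{op}\ b)=(a\ \mathrm{op}\ b)(1+\delta),\qquad
\fl\Big(\sum_ja_j\Big)=\sum_j(1+\delta_j)a_j,\qquad |\delta|,|\delta_j|\le u,
\end{equation}
for $\mathrm{op}=+,-,\times,/$ and for sums of $O(n)$ terms, computed at linear cost. Kahan's summation gives $u=O(\epsilon)$ when $n\epsilon\le1$, and pairwise summation gives $u=O(\epsilon\log n)$; see \cite[Lemma 3.5 and Chapter 4]{BOOK}. Integer constants and the roots of unity used by the FFT are available with relative error at most $u$. Comparing two real numbers, and reading or setting a binary exponent, are exact operations. As usual, we assume that there is no overflow or underflow. An implementation would keep exponents in separate integers, as \cite{MASC} does for $\ell(t)$.

We call an algorithm {\it exact} if it returns the exact answer when there are no rounding errors. Our algorithms are not told the value of $u$ or $\epsilon$. In the theorems, $n\ge2$, the positive constants $c$ and $C$ are absolute, and so are the constants in the operation counts.

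\begin{thm}\label{thmMain}
There is an exact algorithm which computes all the $S_i$ and $P_i$ in \eqref{SP} in $O(n\log^2n)$ operations. If $nu\le c$, then for all distinct $z_j$ and all $q_j$ the computed values satisfy
\begin{equation}\label{mainBound}
|\hat S_i-S_i|\le Cu\sum_{j\ne i}\frac{|q_j|}{|z_i-z_j|}
\qquad\text{and}\qquad
|\hat P_i-P_i|\le Cnu\,|P_i|.
\end{equation}
\end{thm}

\begin{thm}\label{thmInterp}
There is an exact algorithm which, given distinct nodes $x_j$, values $f_j$ and any $n$ points $t$, computes the weights $\lambda_j$ and the values $p(t;f)$ in $O(n\log^2n)$ operations. If $nu\le c$, then the weights have relative errors at most $Cnu$, and the value computed at each $t$ equals $p(t;\tilde f)$ for a vector $\tilde f$, depending on $t$, with
\begin{equation}\label{back}
|\tilde f_j-f_j|\le Cnu\,|f_j|.
\end{equation}
At the same cost we obtain the vector $a$ of monomial coefficients of $p$, with
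\begin{equation}\label{coef}
\|\hat a-a\|_2\le Cnu\max_{|t|=1}\sum_j|f_j\ell_j(t)|,
\end{equation}
where the $\ell_j$ are the Lagrange basis polynomials.
\end{thm}

\begin{thm}\label{thmEval}
Let $p(t)=\sum_{j=0}^{n-1}a_jt^j$ and $nu\le c$. There are exact algorithms which evaluate $p$
\begin{itemize}
\item[(a)] at any $n$ points with $|t|\le1+1/n$ in $O(n\log^2n)$ operations, with errors at most $Cnu\sum_j|a_j|$;
\item[(b)] at any $n$ complex points in $O(n\log^3n)$ operations, with error at most $Cnu\sum_j|a_j||t|^j$ at each point $t$.
\end{itemize}
\end{thm}

With $u=O(\epsilon)$ these are, up to constant factors, the bounds known for the quadratic algorithms. The bounds \eqref{mainBound} are those of direct summation and multiplication, \eqref{back} is Higham's bound for \eqref{first}, and Theorem~\ref{thmEval}(b) is the bound for Horner's rule \cite[\S5.1]{BOOK}. The constants do not depend on the spacing or the magnitude of the points.

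For rounded Chebyshev points, Theorem~\ref{thmInterp} provides the accurate weights that \cite{MASC} asks for, by Fourier techniques and at nearly linear cost. Theorem~\ref{thmMain} also evaluates the numerator and the denominator of any barycentric rational function as accurately as direct summation does. For points on the unit circle, Theorem~\ref{thmEval}(a) is a stable nonuniform FFT without truncation error.

These are results about what is possible. The constants in our operation counts are large, we have not implemented the algorithm, and for a fixed tolerance a truncated multipole method takes fewer operations. What is new is that a single exact algorithm is both fast and stable at every precision.

\section{The classical algorithms and their repair}\label{secCure}

\subsection{Padding a polynomial}

The instability is present even in the easiest case of \eqref{SP}, in which the sources are far from the targets. After a change of variables, we must then evaluate
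\[
\sum_w\frac{q_w}{1-wv}\qquad\text{and}\qquad D(v):=\prod_w(1-wv),
\]
where $w$ ranges over $k$ sources, $v$ ranges over $k$ targets, and $|w|,|v|\le\rho$ for a small constant $\rho$. The classical method writes the sum over the common denominator $D$ and works with coefficients. If all the $w$ are close to $\rho$ and $v=\rho$, then the moduli of the terms of $D(v)$ add up to about $(1+\rho^2)^k$, whereas $D(v)\approx(1-\rho^2)^k$. There is exponential cancellation for every fixed $\rho$. It disappears for points of modulus $O(1/k)$, a case exploited by Ritzmann \cite{RITZ}, but a fast decomposition of \eqref{SP} cannot afford so much separation.

Our remedy is to add $O(k)$ fictitious sources without charge, chosen so that the first power sums of the enlarged set vanish. We place them at the vertices of regular polygons. Let $m\ge2$ and $k\ge m^2$ be powers of two, and let $s_l:=\sum_ww^l$. For $1\le j<m$, define integers $e_j$ and complex numbers $b_j$ by
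\begin{equation}\label{defb}
e_j:=\max\{1,\;k\,8^{-\lfloor\log_2j\rfloor}\},\qquad
j\,e_j\,b_j:=-s_j-\sum_{i\mid j,\ i<j}i\,e_i\,b_i^{\,j/i},
\end{equation}
and set
\begin{equation}\label{defG}
G(v):=\prod_{j=1}^{m-1}(1-b_jv^j)^{e_j},\qquad 1+U:=DG.
\end{equation}
With all $e_j=1$, this would be the factorization of power series familiar from the theory of Witt vectors. Our multiplicities keep the $b_j$ small and the degree of $G$ linear in $k$.

\begin{lem}\label{lemPad}
Suppose that there are at most $k$ points $w$, not necessarily distinct, with $|w|\le2\rho$. Then $\deg G\le7k/2$, $|b_j|\le(C\rho)^j$, and
\begin{equation}\label{logDG}
\log(1+U)=-\sum_{l\ge m}\frac{v^l}{l}\Big(s_l+\sum_{j\mid l,\ j<m}j\,e_j\,b_j^{\,l/j}\Big).
\end{equation}
\end{lem}

For $m\approx\log_2n$, the coefficients of $U$ are smaller than a high power of $1/n$, so $1+U$ is a harmless denominator. The sum becomes a Taylor polynomial with $m$ terms plus a tiny fraction over $1+U$, and the product becomes $(1+U)/G$. The Taylor polynomial and $G$ can be evaluated directly in $O(\log n)$ operations per target. Fast polynomial arithmetic is needed only for the tiny parts, which we keep in full.

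\subsection{Reduction to separated groups}\label{subGroups}

From now on $\rho$ is a small power of two, and $m$ is the power of two with $\log_2n\le m<2\log_2n$. We order the points in a suitable way and halve the list repeatedly, as evenly as possible. This gives a binary tree of {\it groups}. Its {\it levels} are indexed by the powers of two $k$ from $2^{\lceil\log_2n\rceil}$ down to the {\it bottom} level $m^2$. There are at most $m$ levels, and a group of level $k$ has between $k/2$ and $k$ points.

A {\it frame} has a center $c$, which is one of the points, a radius $R$, which is a power of two, and a type. It defines a coordinate $w$ and a weight $\omega$:
\[
\text{interior: } w(z)=\frac{z-c}{R},\ \ \omega(z)=1;\qquad
\text{exterior: } w(z)=\frac{R}{z-c},\ \ \omega(z)=\frac1{z-c}.
\]
A {\it packet} is a group with a frame such that $|w|\le\rho$ on the group. A {\it couple} consists of two packets of the same level, center and radius, and of opposite types. If $z$ is in one packet of a couple and $x$ is in the other then, using for each point the frame of its own packet,
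\begin{equation}\label{kernel}
\frac1{z-x}=\pm\frac{\omega(z)\,\omega(x)}{1-w(x)\,w(z)},
\end{equation}
with the plus sign when $z$ is in the exterior packet. A couple is thus an instance of the easy case above.

Treating each couple separately would cost $O(n\log^3n)$ operations in all. To share the work, we connect packets. A {\it link} goes from a packet to a packet of one of the two children of its group. We mark the quantities of the child with primes. Either the two frames are equal, and then we put $\kappa=1$, or the link is {\it proper}, which means that
\begin{equation}\label{link}
w=\alpha+\frac{\beta w'}{1-\gamma w'},\qquad
\omega=\frac{\kappa\,\omega'}{1-\gamma w'},\qquad
|\alpha|,|\gamma|\le2\rho,\quad|\beta|\le4\rho^2.
\end{equation}
Each of $\alpha,\beta,\gamma,\kappa$ is required to be zero or a product of at most four factors from $R^{\pm1}$, $R'^{\pm1}$ and $\pm(c-c')^{\pm1}$.

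\begin{lem}\label{lemGeo}
For fixed $\rho\le1/4$ and small $u$, we can order the points and construct packets, links and couples in $O(n\log^2n)$ rounded operations, so that:
\begin{itemize}
\item[(i)] There are $O(n/k)$ packets and couples of level $k$. Each packet above the bottom has exactly one link for each child of its group.
\item[(ii)] Apart from a list of $O(nm^2)$ {\rm near pairs}, every pair of distinct points is split between the two packets of exactly one couple. No couple splits a near pair.
\end{itemize}
\end{lem}

The couples form a semi-separated pair decomposition in the sense of Varadarajan \cite{VAR}, and such decompositions of total size $O(n\log n)$ are known \cite{ABFG}. We need the links as well, so Appendix~\ref{apGeo} gives a complete construction.

\section{Conclusions and future work}\label{secEnd}

The instability of the classical fast algorithms is not a price that has to be paid for their speed and exactness. Interpolation, evaluation in the unit disc and Trummer's problem have exact solutions in $O(n\log^2n)$ operations with the error bounds of the direct methods. We do not know whether the extra logarithm in Theorem~\ref{thmEval}(b) is needed. It also remains to be seen whether padding can be tuned to compete with truncation in multiple precision software, and whether it extends to the solution of Toeplitz systems.

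\appendix

\section{Proofs}

\subsection{Notation and conventions}\label{subNotation}

The norm $\|X\|$ of a polynomial is the sum of the moduli of its coefficients. The letter $C$ denotes absolute constants, which may change from one occurrence to the next and {\it do not depend on $\rho$}. The constants in operation counts may depend on $\rho$, which is itself fixed below. In proving Theorem~\ref{thmMain} we assume that $n\ge n_0(\rho)$, since for smaller $n$ we can evaluate \eqref{SP} directly. By Lemma~\ref{lemGeo}, we may then assume that there are at most $n$ packets, links and couples in all.

Once these objects have been constructed, the algorithm makes no more decisions. Each computed number $\hat y$ is then a function of the remaining errors $\delta$ in \eqref{model} and in the constants. An {\it $\eta$-run} is an execution with arbitrary complex errors $|\delta|\le\eta$, and a {\it rough run} is a $(1/n)$-run. The exact execution and the actual one are both rough runs. If $\hat y$ is holomorphic in $\delta$ and $|\hat y|\le\Gamma$ in all $\eta$-runs, with $\eta\ge u$, then the actual execution has
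\begin{equation}\label{schwarz}
|\hat y-y|\le2\Gamma u/\eta .
\end{equation}
This is Schwarz's lemma for $\zeta\mapsto\hat y(\zeta\eta\delta/u)-\hat y(0)$, where $\delta$ is the vector of actual errors. It lets us bound magnitudes instead of following errors. Holomorphy holds whenever we use \eqref{schwarz}, because we only divide by numbers close to $1$ and by fixed nonzero numbers multiplied by factors $(1+\delta)^{\pm1}$.

A polynomial or a number is {\it small} if its computed norm is at most $(C\rho)^m$ in all rough runs. Since $n\le2^m$, multiplication by $n^C$ or $C^m$ preserves smallness. Only finitely many constants arise in this way, and we fix $\rho$ so that $C\rho\le2^{-10}$ for all of them. Small polynomials then have norm at most $n^{-10}$. This is the hypothesis of Lemma~\ref{lemNear}, and the inductions below verify it as they proceed.

We say that a number is {\it directly computed} if its computed value is its exact value times a bounded number of factors $(1+\delta)^{\pm1}$. This is the case for $w(z)$, $\omega(z)$, $\alpha$, $\beta$, $\gamma$ and $\kappa$. In a rough run their moduli grow by a factor of at most $3/2$.

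We multiply polynomials by the radix two FFT. In it each input reaches each output by a single path, with $O(\log n)$ roundings. Hence, in a rough run and for degrees $O(n)$,
\begin{equation}\label{fft}
\text{each coefficient of }\fl(XY)\text{ has modulus at most }2\|X\|\|Y\|,
\end{equation}
and so $\|\fl(XY)\|\le n^2\|X\|\|Y\|$. A polynomial written as $1+U$ is always stored as $U$. For instance, we compute $X(1+U)$ as $X+XU$, and we store $(1+U)(1+V)$ as $U+V+UV$.

\subsection{An overview of the proof of Theorem \ref{thmMain}}

Like the multipole method, the algorithm makes one pass up the tree and one pass down. The upward pass computes the padded fraction of each packet. The downward pass delivers the tiny parts of these fractions to the targets. Where a multipole method would truncate a series, it takes a remainder modulo a padded polynomial that vanishes at the targets, and so loses nothing. We need three tools. The first is arithmetic near $1$.

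\begin{lem}\label{lemNear}
Let $X$ and $U$ have degrees less than $d\le80n$, with $\|U\|\le n^{-10}$. The following can be computed exactly in $O(d\log d)$ operations, with the stated bounds in rough runs.
\begin{itemize}
\item[(a)] $X(1+U)$ and $X/(1+U)$ modulo $v^d$, with norms at most $2\|X\|$.
\item[(b)] If $U(0)=0$, the series $e^U-1$ modulo $v^d$, with norm at most $2\|U\|$ and constant term zero.
\item[(c)] If $U(0)=0$ and $\deg U\le h\le d$, the remainder of $X$ modulo $v^h(1+U(1/v))$, with norm at most $(1+2/n)\|X\|$.
\end{itemize}
\end{lem}

The second tool changes frames. Define
\[
(T_{\alpha,\beta,\gamma}X)(v):=\frac{X(\phi(v))}{1-\gamma v},\qquad
\phi(v):=\alpha+\frac{\beta v}{1-\gamma v}.
\]

\begin{lem}\label{lemMove}
Let $|\alpha|,|\gamma|\le3\rho$, $|\beta|\le9\rho^2$ and $\deg X<d\le80n$. We can compute $T_{\alpha,\beta,\gamma}X$ and $X\circ\phi$ modulo $v^d$ exactly in $O(d\log d)$ operations. In rough runs, their coefficients of order $j$ have modulus at most $C(C\rho)^j\|X\|$.
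\end{lem}

In particular, both results have norm at most $C\|X\|$, and their parts of order at least $m$ have norm at most $(C\rho)^m\|X\|$. The third tool is the numerical form of Lemma~\ref{lemPad}.

\begin{lem}\label{lemPadNum}
In Lemma~\ref{lemPad}, let $k\le16n$, let the $w$ be directly computed, and compute $s_1,\dots,s_m$ and the $b_j$ from their definitions, in $O(km)$ operations.
\begin{itemize}
\item[(a)] For a directly computed $v$ with $|v|\le\rho$, we can evaluate $G(v)$ in $O(m)$ operations with relative error at most $Cku$.
\item[(b)] If we have computed $\sum_{m<l<5k}s_lv^l$ and it is small, then we can compute $U$ in $O(k\log k)$ operations, and $U$ is small.
\end{itemize}
\end{lem}

\subsection{Proof of Theorem \ref{thmMain}}

For a packet of level $k$ with group $B$, write $q_x$ for the charge at $x$ and define
\[
F(v):=\sum_{x\in B}\frac{q_x\,\omega(x)}{1-w(x)v},\qquad Q:=\sum_{x\in B}|q_x\,\omega(x)|.
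\]
Let $D$, $G$ and $U$ correspond to the points $w(x)$ as in \eqref{defG}, and let $L$ be the Taylor polynomial $F \bmod v^m$. Since $\deg(DG)\le9k/2$ and $m\le k/2$,
\begin{equation}\label{split}
F=L+\frac{N}{1+U}
\end{equation}
for a polynomial $N$, and both $N$ and $U$ have degree less than $5k$.

\paragraph{The upward pass.}
We compute $L$, $N$ and $U$ for every packet, starting at the bottom, and show that in rough runs
\begin{equation}\label{up}
\|\hat L\|\le CQ,\qquad\|\hat N\|\le(C\rho)^mQ,\qquad\|\hat U\|\le(C\rho)^m.
\end{equation}
The coefficients $\sum_xq_x\omega(x)w(x)^j$ of $L$ are computed from the points in $O(km)$ operations, which gives the first bound. Next we compute $H:=(F-L)\bmod v^{5k}$. At the bottom we do this from the points too, in $O(k^2)$ operations, and $\|\hat H\|\le(C\rho)^mQ$.

Above the bottom, $F$ is the sum of one contribution from each of the two links. If the frames are equal, the contribution is $F'=L'+N'/(1+U')$, and $L'$ has no terms of order $m$ or more. For a proper link, \eqref{link} gives
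\[
\frac{\omega}{1-wv}=\frac{\kappa}{1-\alpha v}\cdot\frac{\omega'}{1-w'\psi(v)},
\qquad\psi(v):=\gamma+\frac{\beta v}{1-\alpha v}.
\]
With $T=T_{\gamma,\beta,\alpha}$, the contribution is therefore
\[
\kappa\,TF'=\kappa\Big(TL'+\frac{TN'}{1+U'\circ\psi}\Big).
\]
We expand both contributions modulo $v^{5k}$ by Lemmas~\ref{lemNear} and \ref{lemMove}, and add their terms of order at least $m$. Since $U'$ and $U'\circ\psi$ are small,
\[
\|\hat H\|\le\sum_{\text{links}}|\kappa|\big((C\rho)^mQ'+C\|\hat N'\|\big).
\]
By \eqref{link} we have $|\kappa\omega'|\le2|\omega|$ on the child group, so $\sum|\kappa|Q'\le2Q$. Once $U$ is known, we set $N=H(1+U)\bmod v^{5k}$, and $\|\hat N\|\le2\|\hat H\|$. Hence $\|\hat H\|\le\theta_kQ$ at level $k$, where
\[
\theta_{m^2}=(C\rho)^m\qquad\text{and}\qquad\theta_{2k}=C\theta_k+(C\rho)^m.
\]
There are at most $m$ levels, so all $\theta_k\le(C\rho)^m$, with a larger constant.

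To obtain $U$, we carry out the same pass simultaneously for the charges $q_x=1$. For these charges, $F=\sum_ls_lv^l$ and $Q\le k$ in an interior frame, while $RF=\sum_ls_{l+1}v^l$ and $RQ\le k$ in an exterior frame. The polynomial $H$ of a packet depends only on lower levels. It supplies the power sums required by Lemma~\ref{lemPadNum}(b), which then yields a small $U$. The constants in the recurrence for $\theta_k$ depend on the $U$ of lower levels only through the hypothesis of Lemma~\ref{lemNear}. Thus the constants in \eqref{up} are the same at all levels, and the induction is complete.

\paragraph{The main terms.}
Let $\tau$ be a packet with group $B$, and let $z$ belong to a packet coupled with $\tau$. Write $w^*$ and $\omega^*$ for the coordinate and the weight of $z$ in the frame opposite to that of $\tau$. By \eqref{kernel}, \eqref{split} and \eqref{defG},
\begin{align}
\sum_{x\in B}\frac{q_x}{z-x}&=\pm\omega^*L(w^*)+\Phi_\tau(z),
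&\Phi_\tau(z)&:=\pm\frac{\omega^*N(w^*)}{1+U(w^*)},\label{sumSplit}\\
\prod_{x\in B}(z-x)&=\frac{\Psi_\tau(z)}{(\pm\omega^*)^{|B|}\,G(w^*)\prod_{x\in B}\omega(x)},
&\Psi_\tau(z)&:=1+U(w^*).\label{prodSplit}
\end{align}
Equation \eqref{kernel} also shows that
\begin{equation}\label{mass}
|\omega^*|\,Q\le2\,\Sigma_\tau(z),\qquad\text{where}\quad\Sigma_\tau(z):=\sum_{x\in B}\frac{|q_x|}{|z-x|}.
\end{equation}
We evaluate $\omega^*L(w^*)$ by Horner's rule. In the actual execution, each term $q_x\omega^*\omega(x)(w(x)w^*)^j$ in it acquires a relative error of at most $(1+Cu)^{j+1}-1\le C2^ju$. As $|w(x)w^*|\le\rho^2$, the result has error at most $Cu\Sigma_\tau(z)$ and modulus at most $C\Sigma_\tau(z)$.

We evaluate the denominator in \eqref{prodSplit} by repeated squaring and Lemma~\ref{lemPadNum}(a), computing $\prod\omega(x)$ once per packet. Its relative error is at most $C|B|u$. Both evaluations take $O(m)$ operations per point $z$.

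\paragraph{The downward pass.}
For a packet $\pi$, let $I(\pi)$ be the set of packets coupled with $\pi$ or with a packet from which a chain of links leads to $\pi$. By Lemma~\ref{lemGeo}(i), at most one chain leads from a given packet to $\pi$. So the couples and links that feed $\pi$ form a tree, of size at most $n$ and depth at most $m$.

Starting at the top, we compute for each packet $\pi$ of level $k$ a triple $(X,Y,Z)$ of polynomials of degree less than $5k$ such that, at all points $z$ of $\pi$,
\begin{equation}\label{inv}
\sum_{\tau\in I(\pi)}\Phi_\tau(z)=\frac{\omega(z)X(w(z))}{1+Y(w(z))},\qquad
\prod_{\tau\in I(\pi)}\Psi_\tau(z)=\frac{1+Y(w(z))}{1+Z(w(z))}.
\end{equation}
We use four operations on triples which satisfy \eqref{inv} for subsets of $I(\pi)$. The empty set has the triple $(0,0,0)$.

\begin{enumerate}
\item {\it Start.} A packet $\tau$ coupled with $\pi$ gives the triple $(\pm N_\tau,U_\tau,0)$.

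\item {\it Move.} A triple passes unchanged through a link with equal frames. For a proper link leaving level $k$, apply Lemmas~\ref{lemPad} and \ref{lemPadNum}(b) to $5k$ copies of $\gamma$, with $8k$ in place of $k$ and $s_l=5k\gamma^l$. This gives a small $W$ with $1+W=(1-\gamma v)^{5k}G_\gamma$ and $\deg G_\gamma\le28k$. Define
\begin{gather*}
X':=\kappa(1+W)\,T_{\alpha,\beta,\gamma}X,\\
1+Y':=(1+W)(1+Y\circ\phi),\qquad 1+Z':=(1+W)(1+Z\circ\phi).
\end{gather*}
By \eqref{link}, the new triple represents the same two functions in the new frame. The factor $(1-\gamma v)^{5k}$ clears all denominators, so $X'$, $Y'$ and $Z'$ are polynomials of degree at most $33k$. Computing them modulo $v^{40k}$ is therefore exact.

\item {\it Reduce.} In a packet $\pi$ of level $k$, replace $X$, $Y$ and $Z$ by their remainders modulo $v^{5k}(1+U_\pi(1/v))$. This modulus is a multiple of $\prod_{z\in\pi}(v-w(z))$, so \eqref{inv} is preserved. We reduce after every move and every merge.

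\item {\it Merge.} Triples for two disjoint subsets of $I(\pi)$ give, for their union,
\[
(X_1+X_2+X_1Y_2+X_2Y_1,\quad Y_1+Y_2+Y_1Y_2,\quad Z_1+Z_2+Z_1Z_2).
\]
\end{enumerate}
The triple of $\pi$ is obtained by merging, one at a time, the triples from its couples and from its incoming links.

Consider a rough run, and write $\xi=\|\hat X\|$ and $y=\|\hat Y\|+\|\hat Z\|$. By \eqref{up}, a start has $\xi\le(C\rho)^mQ_\tau$ and $y\le(C\rho)^m$. As long as all $y\le n^{-10}$, the bound \eqref{fft} and Lemmas~\ref{lemNear} and \ref{lemMove} give, reductions included,
\begin{align*}
\text{move:}\quad&\xi'\le C|\kappa|\,\xi, & y'&\le Cy+(C\rho)^m,\\
\text{merge:}\quad&\xi\le(1+C/n)(\xi_1+\xi_2), & y&\le(1+C/n)(y_1+y_2).
\end{align*}
A packet performs at most $n$ merges, and together they contribute a bounded factor. Induction over the tree that feeds $\pi$ now shows that $y\le nC^m(C\rho)^m$ at every stage. Thus $Y$ and $Z$ are small, as the induction requires. In the same way,
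\[
\|\hat X\|\le(C\rho)^m\sum_{\tau\in I(\pi)}K_\tau Q_\tau,
\]
where $K_\tau$ is the product of the $|\kappa|$ along the chain from the partner of $\tau$ to $\pi$. Using $|\kappa\omega'|\le2|\omega|$ along this chain, we get $K_\tau|\omega(z)|\le2^m|\omega^*|$. By \eqref{mass},
\begin{equation}\label{down}
|\omega(z)|\,\|\hat X\|\le(C\rho)^m\sum_{\tau\in I(\pi)}\Sigma_\tau(z).
\end{equation}

In each bottom packet we evaluate $X$, $Y$ and $Z$ at all its points by Horner's rule. In rough runs the values of $Y$ and $Z$ have modulus at most $n^{-10}$ and, by \eqref{down}, the first quotient in \eqref{inv} has modulus at most $n^{-10}\sum_\tau\Sigma_\tau(z)$. We apply \eqref{schwarz} with $\eta=1/n$. In the actual execution, the first quotient has error at most $u\sum_\tau\Sigma_\tau(z)$, and the values of $Y$ and $Z$ have errors at most $u$. The second quotient in \eqref{inv} then has relative error at most $Cu$.

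\paragraph{Assembling the results.}
Fix $z=z_i$. By Lemma~\ref{lemGeo}(ii), the other points are partitioned into those that form a near pair with $z$ and the groups of the packets $\tau$ coupled with packets that contain $z$. By Lemma~\ref{lemGeo}(i), each such $\tau$ belongs to $I(\pi)$ for exactly one bottom packet $\pi$ containing $z$.

Hence $S_i$ is exactly the sum of the near terms $q_x/(z-x)$, of the terms $\pm\omega^*L(w^*)$ in \eqref{sumSplit}, and of the first quotients in \eqref{inv} over these $\pi$. The moduli of these $O(n)$ numbers add up to at most $C\sum_{j\ne i}|q_j|/|z_i-z_j|$, and their errors to at most $Cu$ times this sum. Now \eqref{model} gives the first bound in \eqref{mainBound}.

Similarly, $P_i$ is exactly the product of the near factors $z-x$ and of the second quotients in \eqref{inv}, divided by the denominators in \eqref{prodSplit}. There are $O(n)$ factors. Their relative errors add up to at most $Cnu$, because $\sum_\tau|B|\le n$. This gives the second bound.

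Finally, each packet, link or couple of level $k$ costs $O(km)$ operations, except that a bottom packet costs $O(k^2)$. Each level above the bottom therefore costs $O(nm)$, and the bottom level and the near pairs cost $O(nm^2)$. The total is $O(n\log^2n)$. \qed

\subsection{Proof of Theorem \ref{thmInterp}}

By sorting, we remove repeated evaluation points and answer $f_j$ when $t=x_j$. Theorem~\ref{thmMain} applied to the nodes gives the $1/\lambda_j$. The value $\ell(t)$ is the product in \eqref{SP} for the union of the nodes and the evaluation points, divided by the product for the evaluation points alone. All these numbers have relative errors at most $Cnu$.

We then compute the sums in \eqref{SP} for the union, with charges $q_j=\fl(\hat\lambda_jf_j)$ at the nodes and zero elsewhere. By \eqref{mainBound}, the sum computed at $t$ can be written as $\sum_j(1+\theta_j)q_j/(t-x_j)$ with $|\theta_j|\le Cu$. Attributing all the relative errors to the $f_j$ gives \eqref{back}.

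For the coefficients, let $\nu$ be the power of two in $[n,2n)$ and let $\Lambda$ be the maximum in \eqref{coef}. We evaluate $p$ at the rounded $\nu$th roots of unity and apply the inverse FFT. A polynomial of degree less than $n$ which is bounded by $\Lambda$ on the unit circle is bounded by $C\Lambda$ for $|t|\le1+u$, and by Bernstein's inequality its derivative is bounded there by $Cn\Lambda$. This applies to $\sum_j\varepsilon_jf_j\ell_j$ for all $|\varepsilon_j|\le1$. So the computed values are within $Cnu\Lambda$ of the values of $p$ at the exact roots. The inverse transform has norm one from the maximum norm to the Euclidean norm, and its own rounding errors contribute at most $Cu\Lambda\log\nu$ \cite[Theorem 24.2]{BOOK}. \qed

\subsection{Proof of Theorem \ref{thmEval}}

(a) We use the usual reduction of a Vandermonde matrix to a Cauchy matrix \cite{PAN}. Let $\nu$ be as above, $r=1+4/\nu$ and $A=\sum|a_j|$. Let $g$ be the polynomial with the computed coefficients $\fl(a_jr^j)$, and let $s=\fl(t/r)$. Then $\|g\|\le CA$, $|g(s)-p(t)|\le CnuA$ and $|s|\le1-1/(3\nu)$. With $\zeta$ ranging over the $\nu$th roots of unity,
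\[
g(s)=\frac{s^\nu-1}{\nu}\sum_\zeta\frac{\zeta\,g(\zeta)}{s-\zeta},\qquad
\frac1\nu\sum_\zeta\frac1{|s-\zeta|}\le C\log\nu,\qquad
\frac1\nu\sum_\zeta\frac1{|s-\zeta|^2}\le C\nu.
\]
The FFT gives the $\zeta g(\zeta)$ with errors at most $CuA\log\nu$, and these contribute $CuA\log^2\nu$ to the error in $g(s)$. Rounding the poles $\zeta$ contributes $C\nu uA$. Computing the sum by Theorem~\ref{thmMain}, after removing repeated points $s$, contributes $CuA\log\nu$. Finally $|s^\nu-1|\ge1-e^{-1/3}$, so this factor has relative error at most $C\nu u$, and it contributes $C\nu uA$.

(b) As in \cite{IM}, we match ranges of $|t|$ with ranges of indices, but we discard no terms. For an interval $J$ of indices, write $p_J(t)=\sum_{j\in J}a_jt^j$ and $\tilde p_J(t)=\sum_{j\in J}|a_j||t|^j$. We may assume that all $t\ne0$. We sort the points by their computed $|t|^2$, so that $|t|\le(1+Cu)|t'|$ when $t$ precedes $t'$.

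We evaluate $p_J$ on an interval $I$ of points recursively, and directly if $|J|=1$. Otherwise we split $J$ into halves $J_-$ and $J_+$, where $J_+$ starts at the index $h$. We can estimate $\tilde p_{J_\pm}(t)$ within a factor of two in $O(|J|+\log n)$ operations. Bisection with these estimates splits $I$ into consecutive intervals $I_-$ and $I_+$, either of which may be empty, such that the last point $t_-$ of $I_-$ and the first point $t_+$ of $I_+$ satisfy
\[
\tilde p_{J_+}(t_-)\le4\,\tilde p_{J_-}(t_-),\qquad\tilde p_{J_-}(t_+)\le4\,\tilde p_{J_+}(t_+).
\]
For $t\in I_-$ we write
\[
t^{-h}p_{J_+}(t)=\sum_{j\in J_+}\big(a_jt_-^{\,j-h}\big)(t/t_-)^{j-h}
\]
and apply (a) with $|J|$ in place of $n$, in batches of $|J|$ points. The error, including that from rounding the coefficients and the quotients, is at most
\[
C|J|u\,|t_-|^{-h}\tilde p_{J_+}(t_-)\le C|J|u\,|t_-|^{-h}\tilde p_{J_-}(t_-)\le C|J|u\,|t|^{-h}\tilde p_{J_-}(t).
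\]
The last step holds because the exponents $j-h$ are negative on $J_-$. Symmetrically, for $t\in I_+$ we evaluate $t^{-h}p_{J_-}(t)$ as a polynomial in $t_+/t$, with error at most $C|J|u\,|t|^{-h}\tilde p_{J_+}(t)$. We multiply by $t^h$ and recurse on $(I_-,J_-)$ and $(I_+,J_+)$.

Each $p(t)$ is thus a sum of $O(\log n)$ pieces over disjoint sets of indices, and the lengths $|J|$ that occur for it add up to $O(n)$. The errors above total at most $Cnu\sum|a_j||t|^j$, and so do those from the powers $t^h$ and from the final sum. Each of the $O(\log n)$ depths of the recursion costs $O(n\log^2n)$. \qed

\subsection{Proofs of the lemmas}

{\bf Proof of Lemma \ref{lemPad}.}
The integers in $[2^i,2^{i+1})$ add up to at most $\frac32 4^i$. Hence
\[
\deg G\le\sum_{j<m}je_j\le\tfrac32k\sum_{i\ge0}2^{-i}+\tfrac12m^2\le\tfrac72k.
\]
Expanding the logarithms of the factors of $DG$ gives \eqref{logDG} with the sum over all $l\ge1$, and \eqref{defb} says that the terms with $l<m$ vanish.

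For later use, we prove the bound on $b_j$ in all $(1/2)$-runs with directly computed $w$. In such a run $|\hat s_j|\le k(C\rho)^j$. We have $e_j\ge k/j^3$, and $ie_i/(je_j)\le8r^2$ when $j=ri$. Therefore \eqref{defb} gives an absolute constant $C_0\ge1$ with
\[
|\hat b_j|\le(C_0\rho)^j+\sum_{r\mid j,\ r\ge2}\big(C_0|\hat b_{j/r}|\big)^r.
\]
Put $\theta=1/(4C_0^2)$ and $C_1=2C_0/\theta$. We claim that $|\hat b_j|\le\theta(C_1\rho)^j$. The first term above is at most $\frac\theta2(C_1\rho)^j$. By induction, the second is at most $(C_1\rho)^j\sum_{r\ge2}(C_0\theta)^r\le\frac\theta2(C_1\rho)^j$. \qed

{\bf Proof of Lemma \ref{lemNear}.}
We use Newton's iterations for power series \cite{BRENT}, arranged so that the constant $1$ does not take part. Each step doubles the number of correct coefficients and is truncated to that number. For $1+V=1/(1+U)$, start from $V=-U(0)/(1+U(0))$ and iterate
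\[
V\leftarrow-U-UV-V(U+V+UV).
\]
Suppose that $\|U\|\le2n^{-10}$ and $\|\hat V\|\le2\|U\|$. By \eqref{fft}, the computed products have norm at most $Cn^{-8}\|U\|$, so the new $\hat V$ again has norm at most $2\|U\|$. Computing $X+XU$ and $X+XV$ proves (a).

For $1+E=e^U$, start from $E=0$ and keep its constant term zero. If $1+V=1/(1+E)$, then $\log(1+E)=E+J$, where $J=\int_0^vV\,dE$. Newton's step is
\[
E\leftarrow U-J+E(U-E-J).
\]
If $\|\hat E\|\le2\|U\|$, then $\hat J$ and the last product have norms at most $Cn^3\|U\|^2$, so the bound is preserved. This proves (b).

In (c) the modulus is $v^h+U^*$, where $U^*=v^hU(1/v)$ has degree less than $h$. The reversed quotient is obtained by dividing the reversed leading part of $X$ by the series $1+U$. By (a), the computed quotient $M$ has norm at most $2\|X\|$. The remainder is $(X-MU^*)\bmod v^h$, and its computed norm is at most $(1+1/n)(1+2n^{-8})\|X\|$. \qed

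{\bf Proof of Lemma \ref{lemMove}.}
Let $\Pi(a,b)$ be the lower triangular matrix with entries $\binom ija^{i-j}b^j$ for $0\le j\le i<d$. Its transpose maps $X$ to $X(a+bv)$, and $\Pi(a,b)$ itself maps $X$ to $(1-av)^{-1}X(bv/(1-av))\bmod v^d$. Hence
\[
T_{\alpha,\beta,\gamma}X\bmod v^d=\Pi\big(\gamma,\beta/(3\rho)\big)\,\Pi(\alpha,3\rho)^{\mathsf T}X,
\]
and in both matrices $|a|,|b|\le3\rho$.

It is well known that factorials turn $\Pi$ into a convolution, and that this convolution should be rescaled \cite{ASU,GR88}. We use a different scale for each block of rows $K\le i<2K$, with $K=1,2,4,\dots$:
\[
\binom ija^{i-j}b^j=\frac{i!\,(3\rho)^i}{K^i}\cdot\frac{(Ka/3\rho)^{i-j}}{(i-j)!}\cdot\frac{(Kb/3\rho)^j}{j!}.
\]
The first factor is at most $(6\rho)^i$. The other two factors, as sequences in $i-j$ and in $j$, have sums of moduli at most $e^K$. We compute all three by recurrences in $O(K)$ operations, so that in rough runs these bounds grow by a factor of at most $(1+1/n)^{CK}\le C$.

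A block or its transpose is then applied by two diagonal scalings and one FFT product, in $O(K\log 2K)$ operations. By \eqref{fft}, entry $i$ of the computed $\Pi X$ is at most $C(6\rho)^ie^{2K}\|X\|\le C(C\rho)^i\|X\|$. The block contributes to $\Pi^{\mathsf T}X$ a vector of norm at most $CK(6e^2\rho)^K\|X\|$. These contributions and that of the trivial row $i=0$ add up to at most $C\|X\|$. This proves the claim for $T_{\alpha,\beta,\gamma}X$, and direct multiplication by $1-\gamma v$ gives $X\circ\phi$. \qed

{\bf Proof of Lemma \ref{lemPadNum}.}
(a) By the proof of Lemma~\ref{lemPad}, the computed $b_jv^j$ has modulus at most $1/2$ in all $(1/2)$-runs. By \eqref{schwarz} its actual error is at most $2u$, so each factor $1-b_jv^j$ has relative error at most $Cu$. The $e_j$ are nonincreasing powers of two. We multiply the factors in order, and square the partial product $\log_2(e_j/e_{j+1})$ times after the $j$th one, with $e_m:=1$. This takes $O(m)$ operations. The errors of the $j$th factor and of the $j$th multiplication are raised to the power $e_j$, and those of the squarings to the powers $k/2,k/4,\dots,1$. These exponents add up to at most $Ck$.

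(b) We form the series \eqref{logDG} modulo $v^{5k}$ in $O(k\log m)$ operations. In rough runs, the computed $b_j^{\,l/j}$ has modulus at most $(C\rho)^l$, and $|\hat s_m|\le k(C\rho)^m$. Since $\sum je_j\le7k/2$, the series is small. As $\deg U<5k$, Lemma~\ref{lemNear}(b) computes $U$ exactly, and $U$ is small. \qed

\section{Grouping the points}\label{apGeo}

This appendix proves Lemma~\ref{lemGeo}. The constants in $O(\cdot)$ depend on $\rho$. Lengths are needed only up to constant factors, so rounded arithmetic suffices.

\paragraph{The order.}
We use a version of the fair split tree of Callahan and Kosaraju \cite{CK}. Consider a set of at least two points whose bounding box has longer side $b$. Choose a coordinate whose range $[a_0,a_1]$ has length at least $b/2$. Call a point with coordinate $x$ {\it left} if $\fl(x-a_0)\le\fl(a_1-x)$. Scan the sorted coordinates alternately from both ends until a left point is found immediately before one that is not left, and split the set there. A line through the middle third of $[a_0,a_1]$ weakly separates the two parts. We recurse on both.

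We keep each set in two doubly linked lists, sorted by the two coordinates. A scan takes time proportional to the size of the smaller part, which we remove and sort again. A point is in the smaller part at most $\log_2n$ times, so the tree costs $O(n\log^2n)$. We order the points as the leaves of this {\it split tree}. Its nodes are then intervals in the order, and so are the groups of Section~\ref{subGroups}.

For each node and each group $A$ we compute a number $\Delta(A)$ between $\diam A$ and $3\diam A$, which does not increase from parent to child. The {\it $r$-cells} are the maximal nodes with $\Delta\le r$. They partition the points. For fixed $\lambda$:
\begin{itemize}
\item[(P1)] A disc of radius $\lambda r$ meets $O(1)$ $r$-cells.
\item[(P2)] It meets $O(1)$ groups of any one level that have diameter greater than $r$.
\end{itemize}
To prove (P1), enclose the points in a square and cut it recursively along the separating lines. Disjoint nodes receive rectangles with disjoint interiors. By induction, both sides of the rectangle of a node are at least $b/6$, where $b$ refers to its parent. The parent of an $r$-cell, if there is one, has $b>r/5$. So each point of the cell lies in a square of side $r/30$ contained in its rectangle, and comparing areas gives (P1).

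A group in (P2) meets an $r$-cell that meets the disc, and is not contained in that cell. Both are intervals, so the group contains the first or the last point of the cell. Thus (P1) implies (P2).

\paragraph{Interior packets.}
A {\it scale} is a number $\rho^{2i}$ with $i$ an integer. For a scale $R$, let $c_R(z)$ be the first point of the $(\rho R/2)$-cell containing $z$. Then
\[
|z-c_R(z)|\le\rho R/2\qquad\text{and}\qquad c_{R'}(c_R(z))=c_{R'}(z)\quad\text{for }R'\ge R.
\]
We can find $c_R(z)$ in $O(\log n)$ operations by binary search, after storing the $2^i$th ancestors of all nodes.

For a group $A$, let $R_A$ be the least scale with $\Delta(A)\le\rho R_A/2$, so that $\diam A>\rho^3R_A/6$. If $A$ has the same scale as its parent, it inherits the center of the parent. Otherwise its center $c_A$ is $c_{R_A}(z)$, for the first point $z$ of $A$. In both cases $c_{R_A}(c_A)=c_A$ and $|z-c_A|\le\rho R_A$ on $A$. This defines one interior packet for each group, and we link it to those of its children. If the frames differ, then $R'\le\rho^2R$ and $|c-c'|\le2\rho R$, and \eqref{link} holds with
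\[
\alpha=(c'-c)/R,\qquad\beta=R'/R,\qquad\gamma=0,\qquad\kappa=1.
\]

\paragraph{Couples.}
Let $d(c,B)$ be a computed number between $\frac12\dist(c,B)$ and $\dist(c,B)$; it costs $O(|B|)$ operations. We examine unordered pairs $\{A,B\}$ of groups of the same level, starting with the root paired with itself. Say that $R_A\le R_B$. If $A\ne B$ and $d(c_A,B)\ge R_A/\rho$, we couple the interior packet of $A$ with the exterior packet $(B,c_A,R_A)$. Otherwise we reject the pair. Above the bottom we then examine the pairs of their children, and at the bottom we declare their pairs of distinct points to be near.

By (P2), each $A$ is rejected with $O(1)$ groups $B$ such that $R_B\ge R_A$. Hence $O(n/k)$ pairs are examined at level $k$. This proves (ii) and the bound on the number of couples.

\paragraph{Links from exterior packets.}
We work down the levels, identifying equal packets by sorting. Every exterior packet $(B,c,R)$ will satisfy $c=c_R(c)$ and $\dist(c,B)\ge R/\rho$. Let $B'$ be a child of $B$ and put $d=d(c,B')$.

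If $d\ge R_{B'}/\rho$, we link to the interior packet of $B'$. In this case
\[
|c-c'|\ge\dist(c,B')-\rho R'\ge\tfrac12\dist(c,B')\ge\max\{R,R'\}/(2\rho),
\]
and \eqref{link} holds with
\[
\alpha=R/(c'-c),\qquad\gamma=R'/(c-c'),\qquad\beta=\alpha\gamma,\qquad\kappa=1/(c'-c).
\]

If $d<R_{B'}/\rho$, let $R'$ be the maximum of $R$ and the largest scale not exceeding $\rho d/2$. We link to the exterior packet $(B',c',R')$ with $c'=c_{R'}(c)$, and call this packet {\it derived}. If $R'=R$, the frames are equal. Otherwise $R\le\rho^2R'$ and $\dist(c',B')\ge2R'/\rho-\rho R'/2\ge R'/\rho$, and \eqref{link} holds with
\[
\alpha=0,\qquad\beta=R/R',\qquad\gamma=(c-c')/R',\qquad\kappa=1.
\]
In both cases $d<2R'/\rho^3$ and $R'\le2\rho d<2R_{B'}$. Since $R'$ and $R_{B'}$ are scales, every derived packet $(B,c,R)$ satisfies
\begin{equation}\label{derived}
R/\rho\le\dist(c,B)\le5R/\rho^3\qquad\text{and}\qquad R\le R_B.
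\end{equation}

\paragraph{Counting the derived packets.}
Fix a level $k$, and call {\it anchors} the $O(n/k)$ centers $c_A$ of the groups of level at least $k$. By construction, each derived packet $(B,c,R)$ of level $k$ has $c=c_R(a)$ for some anchor $a$. Take the first such $a$ in the order of the points. By \eqref{derived}, $\dist(a,B)$ is within constant factors of $R$. So each pair $(B,a)$ corresponds to $O(1)$ packets, and it suffices to count these pairs.

Let $h(a)$, possibly infinite, be the supremum of the scales $R$ for which $a$ is the first anchor in its $(\rho R/2)$-cell. For our pairs $R\le\min\{h(a),R_B\}$, and hence
\[
\dist(a,B)=O\big(\min\{h(a),R_B\}\big).
\]
By (P2), each $a$ occurs with $O(1)$ groups $B$ such that $h(a)\le R_B$. If $h(a)>R_B$, then $a$ is the first anchor of a $(\rho R_B/2)$-cell within distance $O(R_B)$ of $c_B$. By (P1), each $B$ occurs with $O(1)$ such anchors. There are therefore $O(n/k)$ derived packets of level $k$, which proves (i).

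Each examined pair and each link costs $O(k+\log n)$ operations, so the construction after the split tree costs $O(n\log n)$. \qed

\end{document}
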